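\documentclass[leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Mthm}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathbb L}
\newcommand{\GG}{\mathbb G}
\newcommand{\Sb}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\Rm}{\mathrm{Rm}}

\begin{document}
\title[The trace of the Green operator of a $K3$ surface]
{Ricci-flat $K3$ surfaces,\\ the trace of the Green operator,\\ and the Borcherds lift}
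\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the regularized sum of the reciprocals of the Laplace eigenvalues of an arbitrary Ricci-flat $K3$ surface. For volume $1$, it is $1/1152\pi$ times the Borcherds lift of $(E_4-\widehat E_2^{\,2})/\Delta$ at the period of the metric. We also express the lift of $E_4/\Delta$, for which Borcherds conjectured a spectral meaning, in terms of the heat kernel of the scalar Laplacian.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $g$ be a Ricci-flat metric of volume $1$ on a $K3$ surface $X$. Such metrics exist by \cite{Ya}, and they depend on $57$ parameters. Let $0<\lambda_1\le\lambda_2\le\cdots$ be the non-zero eigenvalues of $\Delta_g=d^*d$ on functions, and set $\zeta_g(s)=\sum\lambda_n^{-s}$. This function extends holomorphically to $s=1$, and
$$
\zeta_g(1)=\lim_{s\downarrow0}\Big(\sum_n\frac{e^{-s\lambda_n}}{\lambda_n}-\frac1{16\pi^2s}\Big)
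$$
is the regularized trace of the Green operator.

The lattice $\LL=H^2(X,\mathbb Z)$ has signature $(3,19)$. The self-dual harmonic forms of $g$ span a positive $3$-plane $\varpi(g)\subset\LL_\R$, called the period of $g$. For a positive $3$-plane $v$, let $\ell_v$ be the projection of $\ell\in\LL$ to $v$. With $\tau=x+iy$ and $q=e^{2\pi i\tau}$, the Siegel theta function
$$
\theta(\tau,v)=y^{3/2}\sum_{\ell\in\LL}q^{-\ell^2/2}e^{-2\pi y\,\ell_v^2}
$$
has weight $8$ for $SL_2(\mathbb Z)$. Let $\varphi$ be an almost holomorphic modular form of weight $-8$ with at most a simple pole at the cusp, and let $c_\varphi$ be its coefficient of $q^0y^0$. The Borcherds lift \cite{Bo} of $\varphi$ is
\begin{equation}\label{lift}
\Phi(v,\varphi)=\lim_{T\to\infty}\Big(\int_{\mathcal F_T}\varphi(\tau)\,\theta(\tau,v)\,\frac{dx\,dy}{y^2}-2c_\varphi\sqrt T\Big),
\end{equation}
where $\mathcal F_T$ is the part $y\le T$ of the standard fundamental domain. Let $E_2,E_4$ be the normalized Eisenstein series, let $\widehat E_2=E_2-3/\pi y$, and let $\Delta(\tau)=q\prod(1-q^n)^{24}$. We prove:

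\begin{Mthm}\label{main}
For every Ricci-flat metric $g$ of volume $1$ on a $K3$ surface,
$$
\zeta_g(1)=\frac1{1152\,\pi}\,\Phi\Big(\varpi(g),\frac{E_4-\widehat E_2^{\,2}}{\Delta(\tau)}\Big).
$$
\end{Mthm}

The right hand side involves only a lattice and a $3$-plane. No closed formula is known for the metric or for any $\lambda_n$; see \cite{KTZ}, \cite{FXY} for series expansions of the metric near orbifold limits.

The question behind this formula is due to Borcherds. He observed that $\Phi(\cdot,E_4/\Delta)$ is smooth exactly at the periods of Ricci-flat metrics, and he conjectured that it is essentially a regularized determinant of the Laplacian \cite[Example 15.1]{Bo}. Yoshikawa proved an equivariant analogue for metrics invariant under an involution, where the period lies in a Hermitian symmetric domain \cite{Yo1}, \cite{Yo2}. Formulae for the determinant are announced in the preprint \cite{Tod}. We do not use them, and we assert nothing about $\zeta_g'(0)$. The Main Theorem shows that a formula of the type Borcherds asked for holds at $s=1$, on the whole moduli space.

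We also identify Borcherds' function itself. Let $G(x,y)$ be the Green function of $\Delta_g$ with mean value $0$, and let
$$
m(x)=\lim_{y\to x}\Big(G(x,y)-\frac1{4\pi^2d(x,y)^2}\Big)
$$
be the mass function. Its integral is $\zeta_g(1)$. (See \cite{Lu} for the relation between mass and trace in general.)

\begin{thm}\label{second}
For every Ricci-flat metric $g$ of volume $1$ on a $K3$ surface,
$$
\Phi\Big(\varpi(g),\frac{E_4}{\Delta(\tau)}\Big)
=960\pi\,\zeta_g(1)+240\pi\int_X|dm|^2+\frac1{4608\,\pi^3}\int_X|\nabla\Rm|^2 .
$$
\end{thm}

The last integral is a constant multiple of a heat coefficient of $\Delta_g$ (cf. \cite{Gi}). So all three terms are determined by the scalar heat kernel on the diagonal. The Main Theorem also bounds the spectral gap explicitly in terms of the period.

\begin{cor}\label{gap}
For every such $g$,
$$
\frac1{\lambda_1}\le\frac3{4\pi}+\frac1{1152\,\pi}\,\Phi\Big(\varpi(g),\frac{E_4-\widehat E_2^{\,2}}{\Delta(\tau)}\Big).
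$$
\end{cor}

The period domain has no invariant complex structure, so the curvature formula for Quillen metrics used in \cite{Yo1} is not available. We use instead the hyperbolic $3$-spaces in the period domain, one for each line of anti-self-dual harmonic forms. Along each of them the Green operator is an eigenfunction of the hyperbolic Laplacian. It follows that $\zeta_g(1)$ belongs to a closed system of four elliptic equations. Four theta lifts solve the same system and have the same singularities. We show that the two solutions agree by restricting them to a dense family of compact locally symmetric subspaces. In this way no estimate for collapsing metrics is needed.

Several ingredients come from physics. The lifts that we use occur as one-loop couplings of the heterotic string \cite{KOP}. Second order equations of the shape of ours were derived for such couplings from supersymmetry in \cite{LSWY}, \cite{BCP}, and they suggested our approach. For flat $4$-tori, the analogue of the Main Theorem is an identity between an Epstein zeta value and a theta integral \cite{OP}. Lemma \ref{dirac} goes back to \cite{BCCL} and \cite{HP}.

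In Sect.\,2 we collect facts about hyper-K\"ahler metrics and define four invariants. In Sect.\,3 we derive their differential equations, and in Sect.\,4 we determine their singularities. Sect.\,5 does the same for the theta lifts. The results above are proved in Sect.\,6.

\section{\bf Hyper-K\"ahler structures and the mass function}

\subsection{The period domain and its hyperbolic slices}
Every Ricci-flat metric $g$ on $X$ is hyper-K\"ahler \cite{H1}. We write $I_1,I_2,I_3=I_1I_2$ for the complex structures, $\omega_i$ for their K\"ahler forms, and $\mu$ for the volume form, so that $\omega_i\wedge\omega_j=2\delta_{ij}\mu$. The volume is always $1$, and we omit $\mu$ from integrals of functions.

Let $\GG$ be the Grassmannian of positive $3$-planes in $\LL_\R$, and let $\Gamma=O(\LL)$. A {\it root} is a vector $\delta\in\LL$ with $\delta^2=-2$. The submanifolds $\{v\perp\delta\}$ form a locally finite family in $\GG$. Let $\GG^\circ$ be the complement of their union. We use the Torelli theorem in the following form (cf. \cite[Chap.\,12]{Be}, \cite[Chap.\,8]{BPV}).

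\begin{thm}\label{torelli}
The image of $\varpi$ is $\GG^\circ$. If $\gamma\in\Gamma$ maps $\varpi(g)$ to $\varpi(g')$, then one of $\pm\gamma$ is induced by an isometry between $g$ and $g'$. Every hyper-K\"ahler triple $(\omega_i)$ lies in a smooth family parametrized by the nearby triples of classes with $\la[\omega_i],[\omega_j]\ra=2\delta_{ij}$.
\end{thm}

Set
$$
\Sb=\{(v,e);\ v\in\GG,\ e\in v^\perp,\ e^2=-1\},
$$
and let $\Sb^\circ$ be the part lying over $\GG^\circ$. For $(v,e)\in\Sb$, the space $U=v\oplus\R e$ has signature $(3,1)$. The positive $3$-planes in $U$ form a hyperbolic space $\hh_U$ of curvature $-1$, which we call a {\it slice}. Attaching to each plane its unit normal in $U$, we lift $\hh_U$ to a submanifold of $\Sb$ through $(v,e)$. These lifts foliate $\Sb$. We denote by $\square$ the operator $\dv\operatorname{grad}$ along the leaves. Functions on $\GG$ are also regarded as functions on $\Sb$.

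\subsection{Forms on a hyper-K\"ahler $4$-manifold}
We identify $1$-forms with vectors. A $2$-form $\beta$ corresponds to the skew endomorphism $\hat\beta$ with $\beta(u,u')=\la\hat\beta u,u'\ra$. The norm of $2$-forms is such that $|\omega_i|^2=2$. If $\beta$ is closed and $*\beta=\pm\beta$, then for every $1$-form $\xi$,
\begin{equation}\label{star}
*(\xi\wedge\beta)=\pm\hat\beta\xi,\qquad d\xi\wedge\beta=\pm d^*(\hat\beta\xi)\,\mu .
\end{equation}
In particular $\hat\beta\,du$ is coclosed for every function $u$. Until the end of Sect.\,4, $\Delta$ stands for $\Delta_g$.

\begin{lem}\label{dirac}
Set $I_0=1$. The space of $1$-forms is the orthogonal sum of the four spaces $I_j\,dC^\infty(X)$, $0\le j\le3$. Consequently, if $\Delta u_j=d^*(I_j\xi)$ for $j=1,2,3$ and $d^*\xi'=0$, then
$$
\sum_{j=1}^3\int\la du_j,I_j\xi'\ra=\int\la\xi,\xi'\ra .
$$
\end{lem}

\begin{proof}
The four spaces are orthogonal by \eqref{star}. If $\xi$ is orthogonal to all of them, then $d^*\xi=0$ and $d\xi$ is anti-self-dual. An exact anti-self-dual form vanishes, so $\xi$ is harmonic, and $\xi=0$. The second assertion holds because $I_j^{-1}du_j$ is the component of $\xi$ in $I_j\,dC^\infty(X)$.
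\end{proof}

Let $E$ be the bundle of anti-self-dual $2$-forms. We use local frames $\Sigma^1,\Sigma^2,\Sigma^3$ whose endomorphisms satisfy $S^cS^k=-\delta_{ck}+\epsilon_{ckl}S^l$. The $S^c$ commute with the $I_j$. Repeated indices $c,k,l,r$ are summed. Declaring these frames oriented and orthonormal gives $E$ a dot product and a cross product. Let $D$ be the Levi-Civita connection on $E$. The $E$-valued $2$-form $\Sigma=(\Sigma^c)$ is parallel, and $D^2=F\times$ with
$$
F^c=w_{ck}\Sigma^k,\qquad w=-W .
$$
Here $W$ is the Weyl curvature, a traceless symmetric endomorphism of $E$. We recall the standard formulae (cf. \cite{Be}, \cite{De})
\begin{equation}\label{weyl}
|\Rm|^2=4|w|^2,\quad \int|w|^2=192\pi^2,\quad S^kDw_{ck}=0,\quad D^*Dw=-6w^2+2|w|^2 .
\end{equation}
The last one gives $\int|\nabla\Rm|^2=24\int\tr W^3$.

A symmetric endomorphism $H$ of $TX$ can be written uniquely as $H=\frac h4-\frac12\sum_jh_j^cS^cI_j$, where $h=\tr H$. Then
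\begin{equation}\label{hess}
\begin{gathered}
I_jH+HI_j=\tfrac h2I_j+h_j^cS^c,\qquad S^cH+HS^c=\tfrac h2S^c+\sum_jh_j^cI_j,\\
|H|^2=\tfrac14h^2+\sum_j|h_j|^2 .
\end{gathered}
\end{equation}
When $H$ is the Hessian of $u$, the first two expressions are the endomorphisms of $d(I_jdu)$ and $D(S\,du)^c$.

Let $\alpha=a_c\Sigma^c$ be a closed anti-self-dual form. Its endomorphism $A=a_cS^c$ satisfies $A^2=-|a|^2$, and $|\alpha|^2=2|a|^2$. Set
$$
\eta=Da,\quad \vt=a\times\eta,\quad p=a_c\eta^c=\tfrac12d|a|^2,\quad Y=\hat F^c\eta^c,\quad n_{ck}=\la\eta^c,\eta^k\ra-\tfrac12\delta_{ck}|\eta|^2 .
$$
On $E$-valued $1$-forms we have the operator
$$
(\cJ\xi)^c=\epsilon_{ckl}S^l\xi^k=\xi^c+S^cS^k\xi^k .
$$
Its eigenvalues are $1$ and $-2$, so it is invertible.

\begin{lem}\label{alg}
The following identities hold.
\begin{enumerate}
\item $S^c\eta^c=0$, \ $S^k\eta^c-S^c\eta^k=\epsilon_{ckl}\eta^l$, \ $D^*\eta=-2wa$, \ $\dv p=|\eta|^2+2\,wa\cdot a$.
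\item $A\eta=\vt+Sp$, \ $S^c\vt^c=p$, \ $|\vt|^2=|a|^2|\eta|^2-|p|^2$, \ $\la A\eta,\vt\ra=|a|^2|\eta|^2-2|p|^2$.
\item $\la S^k\eta^c,\eta^l\ra=\epsilon_{clr}n_{kr}$, \ $|Y|^2=|w|^2|\eta|^2+3\tr(w^2n)$.
\item $d^*Y=0$, \ $\dv(\eta^c\otimes\eta^c)=\frac12d|\eta|^2-AY$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first identity is $d\alpha=0$. It gives $\cJ\eta=\eta$, which is the second. Applying $D^*$ to $\cJ\eta=\eta$ and using $D\eta=F\times a$, we get the third, and hence the fourth.

(2) Contract the second identity of (1) with $a_k$ to get $A\eta=\vt+Sp$. Since $S^cA+AS^c=-2a_c$, we have $S^cA\eta^c=-2p$, so $S^c\vt^c=p$. The third identity is Lagrange's. The fourth follows from $|A\eta-\vt|^2=3|p|^2$.

(3) By skewness, $\la S^k\eta^c,\eta^l\ra=\epsilon_{clr}n'_{kr}$ for some matrix $n'$. Pairing $(\cJ\eta)^c=\eta^c$ with $\eta^k$ gives $n'_{kc}-\delta_{ck}\tr n'=\la\eta^c,\eta^k\ra$, so $n'=n$. Now diagonalize $w$. Then $\la S^1\eta^1,S^2\eta^2\ra=n_{33}$ and $w_1w_2=w_3^2-\frac12|w|^2$, and cyclically. Expanding $|Y|^2$ gives the formula.

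(4) By \eqref{star}, $d^*Y\,\mu=-(F\times a)^c\wedge F^c=0$. Commuting derivatives gives
$$
\dv(\eta^c\otimes\eta^c)=-(D^*\eta^c)\eta^c+\tfrac12d|\eta|^2+\hat F^c\vt^c .
$$
Since $\hat F^cS^c=0$, we have $\hat F^c\vt^c=\hat F^cA\eta^c=-2(wa)_c\eta^c-AY$.
\end{proof}

\subsection{The mass function}
Let $k(s,x,y)$ be the heat kernel. Because $g$ is Ricci-flat, the expansion
$$
k\sim(4\pi s)^{-2}e^{-d^2/4s}(u_0+u_1s+\cdots)
$$
has $u_0=1+O(d^4)$ and $u_1=O(d^2)$. Hence the integrand in
\begin{equation}\label{regular}
G(x,y)-\frac1{4\pi^2d^2}=\int_0^\infty\Big(k(s,x,y)-1-\frac{e^{-d^2/4s}}{(4\pi s)^2}\Big)ds
\end{equation}
is bounded near $s=0$, and \eqref{regular} is continuous across the diagonal. In a smooth family of Ricci-flat metrics, the same holds for its derivatives in the parameters, since the expansion may be differentiated. Setting $x=y$ and comparing with the Mellin transform of the heat trace, we see that $m$ is smooth and $\int m=\zeta_g(1)$. Throughout,
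$$
\kappa=\frac1{96\pi^2}.
$$

\begin{prop}\label{poisson}
One has $\Delta m=\kappa|w|^2-2$. Thus $m=\zeta_g(1)+\kappa\,G|w|^2$.
\end{prop}

\begin{proof}
Let $\phi_n$ be orthonormal eigenfunctions for $\lambda_n$. By Lemma \ref{dirac}, the forms $\lambda_n^{-1/2}I_jd\phi_n$, $0\le j\le 3$, are an orthonormal eigenbasis for the Laplacian on $1$-forms. Let $k_1$ be its heat kernel. Since $\Delta(\phi_n^2)=2\lambda_n\phi_n^2-2|d\phi_n|^2$,
$$
\Delta\sum_n\lambda_n^{-1}e^{-s\lambda_n}\phi_n^2=2\,k(s,x,x)-2-\tfrac12\tr k_1(s,x,x).
$$
As $s\to0$, the left side tends to $\Delta m$. By \cite{Gi}, we have modulo $O(s^3)$
$$
(4\pi s)^2k=1+\tfrac1{180}|\Rm|^2s^2,\qquad (4\pi s)^2\tr k_1=4+\big(\tfrac4{180}-\tfrac1{12}\big)|\Rm|^2s^2 .
$$
So the right side tends to $|\Rm|^2/384\pi^2-2$.
\end{proof}

\begin{defn}\label{four}
Let $(v,e)\in\Sb^\circ$. Let $g$ have period $v$, and let $\alpha$ be the harmonic form in the class $\sqrt2\,e$. The function $f=|\alpha|^2-2$ has mean value $0$. We set
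\begin{align*}
C&=\int f\,Gf, & B&=\int\big(mf+\kappa|\eta|^2\big),\\
Z&=\int m=\zeta_g(1), & Q&=\int\big(|dm|^2+\tfrac15\kappa^2\tr W^3\big).
\end{align*}
\end{defn}

By Theorem \ref{torelli}, these are smooth $\Gamma$-invariant functions on $\Sb^\circ$. The functions $Z$ and $Q$ depend only on $v$. For fixed $v$, the functions $B$ and $C$ are polynomials in $e$ of degree at most $4$.

\section{\bf Variation along a hyperbolic slice}

This section is devoted to the following result.

\begin{thm}\label{system}
On $\Sb^\circ$,
\begin{equation}\label{sys}
(\square-15)C=0,\quad(\square-3)B=6C,\quad(\square+1)Z=-B,\quad(\square+1)Q=4B .
\end{equation}
\end{thm}

\subsection{The choice of a gauge}
Fix $(v,e)$, $g$ and $\alpha$ as in Definition \ref{four}. Let $X_j$ be the endomorphism of $\LL_\R$ which exchanges $[\omega_j]$ and $[\alpha]$ and kills their orthogonal complement. For small $t\in\R^3$, choose a smooth family of triples $\omega_i(t)$ in the classes $\exp(\sum t_jX_j)[\omega_i]$. Let $\alpha(t)$ be the harmonic form in the class $\exp(\sum t_jX_j)[\alpha]$. The $t_j$ are normal coordinates on the slice. All derivatives below are taken at $t=0$, where $\square=\sum\p_j^2$ with $\p_j=\p/\p t_j$. Set
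$$
\chi=-Gf,\qquad H=\operatorname{Hess}\chi,\qquad\text{so that}\quad\tr H=f=2|a|^2-2 .
$$

\begin{lem}\label{gauge}
After pulling the family back by a smooth family of diffeomorphisms, we have $\p_j\omega_i=\delta_{ij}\alpha$ and $\square\omega_i=\omega_i$. Then
\begin{align}
\p_j\mu&=0, & \square\mu&=-f\mu,\label{vmu}\\
\p_jg&=-AI_j, & \square g&=(3+f)g,\label{vg}\\
\p_j(g^{-1}\mu)&=AI_j\,\mu, & \square(g^{-1}\mu)&=(3+f)g^{-1}\mu,\label{vD}\\
\p_j\alpha&=\omega_j+d(I_jd\chi), & \square\alpha&=3\alpha+2d(A\,d\chi),\label{va}\\
\p_j(f\mu)&=2d^*(I_jA\,d\chi)\mu, & \square(f\mu)&=2\big(d^*(f\,d\chi)-\Delta|d\chi|^2\big)\mu.\label{vf}
\end{align}
\end{lem}

\begin{proof}
Suppose that $\beta_1,\beta_2,\beta_3$ are exact $2$-forms, and that the symmetric part of the matrix $(\beta_i\wedge\omega_j)$ is scalar. This matrix is then given by four functions of mean value $0$. For a vector field $\xi$, the Lie derivative of $\omega_i$ is $d(I_i\xi)$, and $d(I_i\xi)\wedge\omega_j=d^*(I_jI_i\xi)\mu$. By Lemma \ref{dirac}, the four functions $d^*(I_j\xi)$, $0\le j\le3$, can be prescribed arbitrarily with mean value $0$. So we can make the forms $\beta_i-d(I_i\xi)$ anti-self-dual, and then they vanish.

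Differentiating $\omega_i\wedge\omega_{i'}=2\delta_{ii'}\mu$ shows that this applies to $\beta_i=\p_j\omega_i-\delta_{ij}\alpha$. These forms are therefore removed by diffeomorphisms. Once this is done,
$$
\square\omega_i\wedge\omega_{i'}+\omega_i\wedge\square\omega_{i'}+2\delta_{ii'}\,\alpha\wedge\alpha=2\delta_{ii'}\square\mu .
$$
So the argument applies to $\beta_i=\square\omega_i-\omega_i$, which is removed by the time one flow of $-|t|^2\xi/6$. This also proves \eqref{vmu}.

As maps $TX\to T^*X$ we have $g=\omega_1\omega_2^{-1}\omega_3$, and $\square(\omega_2^{-1})=(2|a|^2-1)\omega_2^{-1}$. This gives \eqref{vg}, and \eqref{vD} follows.

The forms $\p_j\alpha$ and $\square\alpha$ are closed, with classes $[\omega_j]$ and $3[\alpha]$. So they are determined by the derivatives of $\alpha\wedge\omega_i=0$, namely
$$
\p_j\alpha\wedge\omega_i=\delta_{ij}|\alpha|^2\mu,\qquad\square\alpha\wedge\omega_i+2\,\p_i\alpha\wedge\alpha=0 .
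$$
By \eqref{star}, the forms in \eqref{va} satisfy these equations.

Finally, $f\mu=-\alpha\wedge\alpha-2\mu$. This gives the first half of \eqref{vf}. For the second half, \eqref{hess} and the Bochner formula give
$$
\sum_j\p_j\alpha\wedge\p_j\alpha=(6+6f+2f^2-2|H|^2)\mu=\big(6+6f+\Delta|d\chi|^2-2d^*(f\,d\chi)\big)\mu,
$$
while $-2\alpha\wedge\square\alpha=\big(12+10f-2d^*(f\,d\chi)\big)\mu$.
\end{proof}

Let $\cL u=(\Delta u)\mu$. Since $\int u'\cL u=\int g^{-1}(du',du)\mu$, the derivatives of $\cL$ are given by \eqref{vD}. For any family of symmetric operators $\cL$ and any family of solutions of $\cL u=\nu$, differentiating $\int u\nu=2\int u\nu-\int u\cL u$ twice gives
\begin{equation}\label{var}
\square\int u\nu=2\int u\,\square\nu-\int u(\square\cL)u+2\sum_j\int\p_ju\;\cL\,\p_ju .
\end{equation}

\subsection{The variation of the mass}

\begin{prop}\label{mass}
One has $(\square+1)m=-2\chi-\kappa|\eta|^2$.
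\end{prop}

\begin{proof}
Let $\nu$ be an exact $4$-form independent of $t$, and let $\cL u=\nu$. Then $\Delta\p_ju=-d^*(I_jA\,du)$, and $A\,du$ is coclosed. By Lemma \ref{dirac} and \eqref{var},
$$
\square\int u\nu=\int\big(-(3+f)+2|a|^2\big)|du|^2=-\int u\nu .
$$
So $\square+1$ annihilates the bilinear form $\cL^{-1}$ on exact $4$-forms, and hence on exact currents. Now $G(x,y)=\cL^{-1}(\delta_x-\mu,\delta_y-\mu)$. By \eqref{vmu},
\begin{equation}\label{vG}
(\square+1)G(x,y)=-\chi(x)-\chi(y)\qquad(x\ne y).
\end{equation}

It remains to vary $\sigma=d(x,y)^2$ for $y$ near $x$. Let $\gamma\colon[0,1]\to X$ be the geodesic from $x$ to $y$, and let $u$ be its unit tangent at $x$. Since $\sigma$ is the minimum of the energy of paths, \eqref{vg} gives
$$
\p_j\sigma=\int_0^1\la I_j\dot\gamma,A\dot\gamma\ra,\qquad
\square\sigma=\sigma\Big(1+\int_0^1|\alpha|^2\Big)-2\sum_j\operatorname{Ind}(V_j).
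$$
Here $\operatorname{Ind}$ is the index form and $V_j=\p_j\gamma$. Let $\bar\alpha$ be the average of $\alpha$ along $\gamma$, taken with parallel transport. The vectors $I_j\dot\gamma$ are parallel and span $\dot\gamma^\perp$, so $\sum(\p_j\sigma)^2=\frac12\sigma^2|\bar\alpha|^2$. Therefore
\begin{equation}\label{vs}
(\square+1)\frac1\sigma=-\frac1\sigma\Big(\int_0^1|\alpha|^2-|\bar\alpha|^2\Big)+\frac2{\sigma^2}\sum_j\operatorname{Ind}(V_j).
\end{equation}
As $y\to x$ with $u$ fixed, the first term tends to $-\frac1{12}|\nabla_u\alpha|^2$.

Let $\Gamma_j$ be the derivative of the Levi-Civita connection. The field $V_j$ vanishes at both ends and solves the Jacobi equation with right hand side $-\Gamma_j(\dot\gamma,\dot\gamma)$. Hence $\sigma^{-2}\operatorname{Ind}(V_j)\to\frac1{12}|\Gamma_j(u,u)|^2$. Put $A_j=\nabla_{I_ju}A$ for $0\le j\le3$. From \eqref{vg} and $d\alpha=0$ we get
$$
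\Gamma_j(u,u)=-\tfrac12(I_jA_0+A_j)u .
$$
From $d^*\alpha=0$ we get $\sum_{j=1}^3I_jA_ju=-A_0u$. Thus
$$
\sum_{j=1}^3|\Gamma_j(u,u)|^2=|A_0u|^2+\tfrac14\sum_{j=0}^3|A_ju|^2=\tfrac12|\nabla_u\alpha|^2+\tfrac18|\nabla\alpha|^2 .
$$
So \eqref{vs} tends to $\frac1{48}|\nabla\alpha|^2=\frac1{24}|\eta|^2=4\pi^2\kappa|\eta|^2$. By the remark after \eqref{regular}, $\square$ commutes with the limit defining $m$. Together with \eqref{vG}, this proves the proposition.
\end{proof}

\subsection{The variation of the connection}
Identify $E$ with the bundle of anti-self-dual forms of $g(t)$ by the isometry near the identity for which the matrix $\Sigma^c(t)\wedge\Sigma^k(0)$ is symmetric. Write $\p_jD=b_j\times$ and $\square D=b\times$. With $(\xi\times\xi')^c=\epsilon_{ckl}\xi^k\wedge\xi'^l$, we then have
$$
\p_jF=Db_j,\qquad\square F=Db+\sum_jb_j\times b_j .
$$

\begin{lem}\label{conn}
Set $M_{ck}=3a_ca_k+(1-|a|^2)\delta_{ck}$. Then
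$$
\p_j\Sigma=a\,\omega_j,\qquad\square\Sigma=M\Sigma,\qquad b_j=I_j\eta,\qquad b=3\vt+2Sp=\vt+2A\eta .
$$
Moreover, $H=\frac f4-\frac12\sum_j(\p_ja_c)S^cI_j$.
\end{lem}

\begin{proof}
The first two formulae follow by differentiating $\Sigma^c\wedge\omega_i=0$ and $\Sigma^c\wedge\Sigma^k=-2\delta_{ck}\mu$. Next we differentiate the equation of $3$-forms $D\Sigma=0$ and apply $*$, using \eqref{star}. The first derivative gives $\cJ b_j=I_j\eta$, so $b_j=I_j\eta$. The second derivative is $D(M\Sigma)+2\sum b_j\times a\omega_j+b\times\Sigma=0$. It gives
$$
\cJ b=-3A\eta+2Sp+6\vt=3\vt-Sp .
$$
Since $\cJ\vt=\vt+Sp$ and $\cJ Sp=-2Sp$, we obtain $b$. Finally, the anti-self-dual part of $\p_j\alpha$ is $(\p_ja_c)\Sigma^c$. Comparing with \eqref{va} and \eqref{hess} gives the formula for $H$.
\end{proof}

\subsection{Two curvature integrals}

\begin{prop}\label{propN}
Let $N=\int|\eta|^2$. Then
$$
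(\square-3)N=\int\big(f|\eta|^2+4\la AY,d\chi\ra+2|w|^2|d\chi|^2\big).
$$
\end{prop}

\begin{proof}
By Lemma \ref{alg} (1), $(D^*Da)\mu=F\wedge\alpha$ for all $t$. We apply \eqref{var} to this equation and compute its three terms.

For the first term, \eqref{star} and Lemmas \ref{alg}, \ref{gauge} and \ref{conn} give
\begin{align*}
\int a\cdot Db\wedge\alpha&=\int\la A\eta,b\ra=\int\big(3|a|^2|\eta|^2-2|p|^2\big),\\
\sum_j\int a\cdot(b_j\times b_j)\wedge\alpha&=3\int\la A\eta,\vt\ra=\int\big(3|a|^2|\eta|^2-6|p|^2\big),\\
\int a\cdot F\wedge\square\alpha&=3N-2\int\la AY,d\chi\ra,\\
2\sum_j\int a\cdot Db_j\wedge\p_j\alpha&=-2\sum_j\int\eta^c\wedge I_j\eta^c\wedge\big(|a|^2\omega_j+(\p_ja_k)\Sigma^k\big)\\
&=\int\big(-6|a|^2|\eta|^2-f|\eta|^2+4\la H\eta^c,\eta^c\ra\big).
\end{align*}
By Lemma \ref{alg} (4), $\int\la H\eta^c,\eta^c\ra=\int(\frac12f|\eta|^2+\la AY,d\chi\ra)$. Adding, we get
\begin{equation}\label{N1}
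\int a\cdot\square(F\wedge\alpha)=3N+\int\big(f|\eta|^2-8|p|^2+2\la AY,d\chi\ra\big).
\end{equation}

The second term is $\square\int g^{-1}(Da,Da)\mu$ with $a$ held fixed. It equals
\begin{equation}\label{N2}
\int\big((3+f)|\eta|^2-12\la A\eta,\vt\ra+6|\vt|^2+2\la b,\vt\ra\big)=\int\big((3+f)|\eta|^2+8|p|^2\big).
\end{equation}

For the third term, \eqref{hess} gives $D(S\,d\chi)=\frac f2\Sigma+\sum_j(\p_ja)\omega_j$. Apply $*D$. The left side becomes $-\epsilon_{ckl}\hat F^kS^ld\chi=\hat F^cd\chi$. Since $df=4p$, we obtain
$$
\sum_jI_jD\p_ja=2Sp+\hat Fd\chi .
$$
The three terms on the left are $L^2$-orthogonal, by \eqref{star} and $F\wedge\omega_i=0$. The two terms on the right are pointwise orthogonal, because $S^c\hat F^c=0$. Hence
\begin{equation}\label{N3}
\sum_j\int|D\p_ja|^2=\int\big(12|p|^2+|w|^2|d\chi|^2\big).
\end{equation}
Substituting \eqref{N1}, \eqref{N2} and \eqref{N3} into \eqref{var} gives the result.
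\end{proof}

The next proposition is needed only for Theorem \ref{second}.

\begin{prop}\label{propP}
One has $(\square+1)\int\tr w^3=30\int\tr(w^2n)$.
\end{prop}

\begin{proof}
Set
$$
T_1=\int|w|^2|\eta|^2,\quad T_2=\int\tr(w^2n),\quad T_3=\int|a|^2\tr w^3,\quad T_4=\int|w|^2\,wa\cdot a .
$$
Then $\int|w\eta|^2=T_2+\frac12T_1$. By the Cayley--Hamilton theorem, $\int w^3a\cdot a=\frac13T_3+\frac12T_4$. For an $E$-valued $2$-form $\beta$, write $[\beta]=\int(w^2)_{ck}\la\beta^c,\Sigma^k\ra$. We have $D\vt=\eta\times\eta+a\times(F\times a)$. So Lemma \ref{alg} and \eqref{hess} give
\begin{equation}\label{P0}
[b_j\times b_j]=2T_2,\qquad[D\vt]=2T_2+\tfrac43T_3-T_4,\qquad[D(Sp)]=T_1+2T_4 .
\end{equation}
Thus $[\square F]=2T_1+12T_2+4T_3+T_4$. On the other hand, $F=w\Sigma$ gives $\la\square F^c,\Sigma^k\ra=2(\square w+wM)_{ck}$. Using also \eqref{vmu}, we find
\begin{equation}\label{P1}
(\square+1)\int\tr w^3=3T_1+18T_2+4T_3-3T_4+6T_0,
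\end{equation}
where $T_0=\sum_j\int\tr\big(w(\p_jw)^2\big)$.

The endomorphism $\nabla\eta^c$ has trace $2(wa)_c$ and skew part $\frac12(\hat F\times a)^c$. Since $D(I_j\eta)=\p_jF$, its traceless symmetric part is $-\frac12\sum_j(\p_jw_{ck})S^kI_j$, by \eqref{hess}. Hence
\begin{equation}\label{P2}
\int w_{ck}\la\nabla\eta^c,\nabla\eta^k\ra=T_0+\int w^3a\cdot a-\tfrac13T_3=T_0+\tfrac12T_4 .
\end{equation}
Commuting derivatives gives $\nabla^*\nabla\eta^c=-2D(wa)_c-2\epsilon_{ckl}\hat F^k\eta^l$. Put
$$
R_1=\int w_{ck}\la Dw_{cl},\eta^k\ra a_l,\qquad R_2=\int w_{cl}\la Dw_{ck},\eta^k\ra a_l .
$$
By \eqref{weyl} and Lemma \ref{alg} (3), the left side of \eqref{P2} also equals
\begin{equation}\label{P3}
\begin{aligned}
&\int\big(w_{ck}\la\nabla^*\nabla\eta^c,\eta^k\ra-\tfrac12(D^*Dw)_{ck}\la\eta^c,\eta^k\ra\big)\\
&\qquad=(-T_1-2R_1)+(3T_2+\tfrac12T_1).
\end{aligned}
\end{equation}

It remains to find $R_1$. Integration by parts gives
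$$
R_1+R_2=\int\la D(w^2)_{kl},\eta^k\ra a_l=-\tfrac12T_1-T_2-\tfrac23T_3-T_4 .
$$
Since $S^kDw_{kl}=0$, the second identity of Lemma \ref{alg} (1) holds for each column of $Dw$. Therefore $S^kD(w^2)_{ck}=\frac12S^cd|w|^2+\epsilon_{ckr}w_{lk}Dw_{rl}$, and
$$
[D\vt]=-\int\la S^kD(w^2)_{ck},\vt^c\ra=-\tfrac12T_1-T_4+R_1-R_2 .
$$
With \eqref{P0}, these two relations give $2R_1=T_2+\frac23T_3-T_4$. By \eqref{P2} and \eqref{P3}, $6T_0=-3T_1+12T_2-4T_3+3T_4$. So \eqref{P1} equals $30T_2$.
\end{proof}

\subsection{Proof of Theorem \ref{system}}
By \eqref{vmu} and Proposition \ref{mass},
$$
(\square+1)Z=\int\big(-2\chi-\kappa|\eta|^2-mf\big)=-B .
$$

Next apply \eqref{var} to $\cL\chi=-f\mu$. By \eqref{vD} and \eqref{vf}, $\Delta\p_j\chi=-3d^*(I_jA\,d\chi)$. So Lemma \ref{dirac} gives
$$
\square C=\int\big(-8f-(3+f)+18|a|^2\big)|d\chi|^2=15\int|d\chi|^2=15\,C .
$$

By Proposition \ref{poisson}, $\cL m=-\frac\kappa2F^c\wedge F^c-2\mu$. Differentiating, we get
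$$
\Delta\p_jm=d^*(I_j\xi),\qquad\xi=\kappa Y-A\,dm .
$$
The form $\xi$ is coclosed by Lemma \ref{alg} (4). Note that $\int\la dm,d\chi\ra=-\int mf$. By Proposition \ref{mass}, \eqref{vf} and Lemma \ref{dirac},
\begin{align*}
\square\int mf&=\int\big((-m-2\chi-\kappa|\eta|^2)f+4\la\xi,A\,d\chi\ra+2f\la dm,d\chi\ra-2|d\chi|^2\Delta m\big)\\
&=3\int mf+6C-\kappa\int\big(f|\eta|^2+4\la AY,d\chi\ra+2|w|^2|d\chi|^2\big).
\end{align*}
Together with Proposition \ref{propN}, this gives $(\square-3)B=6C$. In the same way,
\begin{align*}
\square\int|dm|^2&=\int\big((3+f)|dm|^2+4\la\xi,A\,dm\ra+2|\xi|^2+2(\square m)\Delta m\big)\\
&=-\int|dm|^2+4B+2\kappa^2\int\big(|Y|^2-|w|^2|\eta|^2\big).
\end{align*}
The last term is $6\kappa^2\int\tr(w^2n)$ by Lemma \ref{alg} (3). Since $W=-w$, Proposition \ref{propP} gives $(\square+1)Q=4B$. \qed

\section{\bf The singularity at a node}

\begin{defn}
A point $v_0$ of a slice $\hh_U$ is a {\it node} if it is orthogonal to exactly one pair of roots $\pm\delta$, and $\delta\notin U^\perp$. We then set $z=\la\delta,e_0\ra$, where $e_0$ is the unit normal of $v_0$ in $U$, and $r(v)=(\delta_v^2)^{1/2}$.
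\end{defn}

On $\hh_U$ we have $r(v)=|z|\sinh d(v,v_0)$. In particular, a punctured neighbourhood of $v_0$ in $\hh_U$ lies in $\GG^\circ$.

\begin{prop}\label{node}
As $v\in\hh_U$ tends to a node,
\begin{equation}\label{res}
\sqrt2\,\pi r\cdot(C,B,Z,Q)\longrightarrow\Big(\frac{z^4}3,\ \frac{z^2}{12},\ 0,\ \frac1{120}\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $v_n\to v_0$, with metrics $g_n$ and forms $\alpha_n$. We may pass to subsequences.

{\it Step 1. There is no collapse.} Fix a small sphere about $v_0$ in $\hh_U$. Let $g_n'$ be a metric whose period is the point of this sphere on the ray from $v_0$ through $v_n$. The $g'_n$ can be chosen in a $C^\infty$-compact family. After a rotation of the triple, only $[\omega_1]$ moves along the ray. It crosses no wall before $v_0$, so it remains a K\"ahler class. By \cite{Ya}, we may therefore take $g_n$ and $g_n'$ K\"ahler for the same complex structure. They then have the same volume form, and $\int\tr_{g_n'}g_n$ is bounded for cohomological reasons. By \cite[Th.\,3.1]{Tos}, the diameter of $g_n$ is bounded. (The proof there uses only these two facts and bounds for $g_n'$ in a finite atlas, so it is uniform in $n$.)

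By volume comparison and \cite{LY}, there is a constant $K$ such that
\begin{equation}\label{noncol}
K^{-1}\rho^4\le\operatorname{Vol}B(x,\rho)\le K\rho^4\quad(\rho\le1),\qquad|G(x,y)|\le K\,d(x,y)^{-2}
\end{equation}
for all $g_n$.

{\it Step 2. $Z$ is bounded.} By \eqref{weyl} and \eqref{noncol}, for each small $\rho$ some ball of radius $\rho$ has $\int|W|^2=O(\rho^4)$. By $\varepsilon$-regularity \cite{An}, \cite{BKN}, there is thus a ball $B(y_n,\rho)$ of fixed radius with uniformly bounded geometry. On it, $G(y_n,\cdot)-1/4\pi^2d(y_n,\cdot)^2$ has bounded Laplacian and bounded boundary values. So $m(y_n)$ is bounded. By \eqref{noncol}, $(G|W|^2)(y_n)$ is bounded as well. By Proposition \ref{poisson}, so is $Z$.

{\it Step 3. There is a single bubble.} Let $\varepsilon_n^{-2}=\max|W|$, attained at $x_n$. Then $\varepsilon_n\to0$. Otherwise a subsequence would converge smoothly modulo diffeomorphisms, and $v_0$ would lie in $\GG^\circ$, as $\Gamma$ acts properly on $\GG$.

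The metrics $\tilde g_n=\varepsilon_n^{-2}g_n$ have bounded geometry. The $L^2$-norms of $W$ and $\alpha_n$ are scale invariant, so $\alpha_n$ is bounded with all its derivatives with respect to $\tilde g_n$. Any pointed limit of $(X,\tilde g_n)$ is a complete hyper-K\"ahler manifold with Euclidean volume growth and square integrable curvature. By \cite{BKN} and \cite{Kr}, it is either $\R^4$, or an ALE space whose second homology is a non-zero root lattice.

In the second case, each root of this lattice gives roots of $\LL$ whose projections to $v_n$ are $O(\varepsilon_n^2)$. For large $n$ these must be $\pm\delta$. So the lattice is $A_1$, the limit is an Eguchi--Hanson space \cite{Kr}, and its exceptional sphere represents $\pm\delta$. This applies to the base points $x_n$. If the sphere of this limit has area $\pi\rho_0^2$, then
\begin{equation}\label{area}
\sqrt2\,r(v_n)/\varepsilon_n^2\longrightarrow\pi\rho_0^2 .
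\end{equation}
Since $\delta^2\ne0$, there cannot be two disjoint such spheres. So base points whose $\tilde g_n$-distance from $x_n$ tends to infinity give the limit $\R^4$, which has no non-zero $L^2$-harmonic forms. Hence, with respect to $\tilde g_n$,
\begin{equation}\label{tail}
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{X\setminus B(x_n,R)}\big(|W|+|\alpha_n|\big)=0 .
\end{equation}

{\it Step 4. Passage to the limit.} Write $(\phi,\phi')_G=\int\phi\,G\phi'$. By Proposition \ref{poisson} and Lemma \ref{alg} (1),
\begin{gather*}
C=(|\alpha|^2,|\alpha|^2)_G,\qquad B=\kappa\,(|W|^2,|\alpha|^2)_G+\kappa\int\la W\alpha,\alpha\ra,\\
Q=\kappa^2(|W|^2,|W|^2)_G+\frac{\kappa^2}5\int\tr W^3 .
\end{gather*}
Replacing $g_n$ by $\tilde g_n$ multiplies each of these five integrals by $\varepsilon_n^2$. By \eqref{noncol}, the rescaled Green functions converge off the diagonal to the decaying Green function of the Eguchi--Hanson space. The Bishop inequality gives
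$$
\int d(x,\cdot)^{-2}|\phi|\le K'\,\|\phi\|_{L^1}^{1/2}\|\phi\|_{L^\infty}^{1/2}.
$$
By this and \eqref{tail}, small neighbourhoods of the diagonal and the complements of large balls about $x_n$ contribute uniformly little. So the five rescaled integrals converge to the corresponding integrals on the Eguchi--Hanson space.

{\it Step 5. Evaluation.} That space has a radial coordinate $\rho\ge\rho_0$. With $u=\rho_0^4/\rho^4$, one has $|d\rho|^2=1-u$, and the radial volume element is $\pi^2\rho^3d\rho$. The eigenvalues of $W$ are $(8,-4,-4)\,u/\rho^2$. The $L^2$-harmonic $2$-forms make up a line \cite{H2}, and they belong to the first eigenvalue. The limit of $\alpha_n$ has period $\pm\sqrt2z$ on the sphere, so $|\alpha|^2=4z^2u/\pi^2\rho^4$.

The integrals of $|\alpha|^2$ and $|W|^2$ up to radius $\rho$ are $z^2(1-u)$ and $12\pi^2(1-u^2)$. For radial functions with such integrals $\Psi(\rho)$ and $\Psi'(\rho)$,
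$$
(\phi,\phi')_G=\int_{\rho_0}^\infty\frac{\Psi\,\Psi'}{\pi^2\rho^3(1-u)}\,d\rho .
$$
The five integrals, in the order of Step 4, are therefore $\rho_0^{-2}$ times
$$
\frac{z^4}{3\pi^2},\qquad\frac{24z^2}5,\qquad\frac{16z^2}5,\qquad\frac{2496\pi^2}{35},\qquad\frac{192\pi^2}7 .
$$
Thus $\pi^2\rho_0^2\varepsilon_n^2\,(C,B,Q)\to(z^4/3,\,z^2/12,\,1/120)$. Now \eqref{res} follows from \eqref{area} and Step 2.
\end{proof}

\section{\bf Theta lifts}

Let $P_k(z)=\exp(-\p_z^2/8\pi y)z^k$. For even $k$ and $(v,e)\in\Sb$, set
$$
\theta_k(\tau,v,e)=y^{3/2}\sum_{\ell\in\LL}P_k(\la\ell,e\ra)\,q^{-\ell^2/2}e^{-2\pi y\,\ell_v^2}.
$$
It has weight $8+k$ by \cite[Th.\,4.1]{Bo}. Let $\varphi$ be almost holomorphic of weight $-8-k$, with at most a simple pole at the cusp. Define $\Phi_0(\varphi)$ by \eqref{lift}. For $k\ge2$, set
$$
\Phi_k(\varphi)=\lim_{T\to\infty}\int_{\mathcal F_T}\varphi\,\theta_k\,\frac{dx\,dy}{y^2}.
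$$

We recall from \cite[Sect.\,6]{Bo} why these limits exist. For $y\ge1$, integration in $x$ leaves only the terms with $\ell^2\ge-2$. The term $\ell=0$ is a linear combination of the functions $y^{-1/2-j}$ with $j\ge k/2$. The sum of the other terms decays exponentially in $y$, with all its derivatives, locally uniformly on $\Sb^\circ$. So $\Phi_k(\varphi)$ is smooth and $\Gamma$-invariant on $\Sb^\circ$. It is a polynomial of degree at most $k$ in $e$.

Near a node, only the terms $\ell=\pm\delta$ can give an unbounded contribution. Let $c'_\varphi$ be the coefficient of $q^{-1}y^0$ in $\varphi$. Since $\int_0^\infty y^{-1/2}e^{-2\pi yr^2}dy=1/\sqrt2r$, we get
\begin{equation}\label{thetares}
\sqrt2\,\pi r\,\Phi_k(\varphi)\longrightarrow2\pi c'_\varphi\,z^k .
\end{equation}

Let $L=-2iy^2\p/\p\bar\tau$ be the lowering operator.

\begin{lem}\label{thetaeq}
One has $(\square+1-k^2)\Phi_k(\varphi)=8\pi\,\Phi_{k+2}(L\varphi)$.
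\end{lem}

\begin{proof}
Let $\ell_1,\ell_2,\ell_3$ be orthonormal coordinates of $\ell_v$, and let $z=\la\ell,e\ra$. On functions of these four variables, $\square$ acts as $\sum_j(z\p_{\ell_j}+\ell_j\p_z)^2$. Put $s=2\pi y$. The Hermite polynomials $P_k$ satisfy
$$
P_k'-2szP_k=-2sP_{k+1},\qquad zP_{k+1}=P_{k+2}+\tfrac{k+1}{2s}P_k,
$$
and $4s^2\p_sP_{k+2}=(k+1)(k+2)P_k$. For $\psi_k=s^{3/2}P_ke^{-s\ell_v^2}$, these give
$$
\square\psi_k=(4s^2\ell_v^2-6s)\psi_{k+2}-3(k+1)\psi_k=-4s^2\p_s\psi_{k+2}+(k^2-1)\psi_k .
$$
So $(\square+1-k^2)\theta_k=-8\pi L\theta_{k+2}$. The product $\varphi\theta_{k+2}$ has weight $2$, and the Stokes formula gives
$$
(\square+1-k^2)\int_{\mathcal F_T}\varphi\theta_k\frac{dx\,dy}{y^2}
=8\pi\int_{\mathcal F_T}(L\varphi)\theta_{k+2}\frac{dx\,dy}{y^2}-8\pi\int_0^1(\varphi\theta_{k+2})(x+iT)\,dx .
$$
The boundary term is $o(1)$ if $k\ge2$. If $k=0$, it is $2c_\varphi\sqrt T+o(1)$, and it cancels the term subtracted in \eqref{lift}.
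\end{proof}

\begin{prop}\label{auto}
The functions
\begin{align*}
C'&=\frac1{6\pi}\Phi_4\Big(\frac1{\Delta}\Big), & B'&=\frac1{24\pi}\Phi_2\Big(\frac{\widehat E_2}{\Delta}\Big),\\
Z'&=\frac1{1152\pi}\Phi_0\Big(\frac{E_4-\widehat E_2^{\,2}}{\Delta}\Big), & Q'&=\frac1{240\pi}\Phi_0\Big(\frac{E_4}{\Delta}\Big)-4Z',
\end{align*}
where $\Delta=\Delta(\tau)$, satisfy \eqref{sys} and \eqref{res}.
\end{prop}

\begin{proof}
Since $L\widehat E_2=3/\pi$, this follows from Lemma \ref{thetaeq} and \eqref{thetares}.
\end{proof}

\section{\bf Proof of the Main Theorem}

Set $\mathbf u=(C-C',B-B',Z-Z',Q-Q')$. By Theorem \ref{system} and Proposition \ref{auto}, it is a smooth $\Gamma$-invariant solution of \eqref{sys} on $\Sb^\circ$. We shall show that it vanishes.

\subsection{Removal of the singularities}

\begin{prop}\label{extend}
The function $\mathbf u$ extends smoothly to $\Sb$.
\end{prop}

\begin{proof}
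Near a node $v_0$ of a slice, $\mathbf u=o(1/d(\cdot,v_0))$ by Propositions \ref{node} and \ref{auto}. The slice has dimension $3$, and the system \eqref{sys} is triangular. The removable singularity theorem, applied to each component in turn, shows that $\mathbf u$ extends across $v_0$ as a solution on the slice.

Now let $(v_0,e_0)\in\Sb$ be such that $\la\delta,e_0\ra\ne0$ for all roots $\delta\perp v_0$. Let $U=v_0\oplus\R e_0$. Take a closed ball $\Omega\subset\hh_U$ about $v_0$, so small that $\Omega\setminus\{v_0\}\subset\GG^\circ$ and that the Dirichlet problem for \eqref{sys} on $\Omega$ is uniquely solvable. We regard $\Omega$ as a subset of $\Sb$. For $h\in O(\LL_\R)$ near $1$, we have $h(\p\Omega)\subset\Sb^\circ$. Let $\mathbf u_h$ be the solution on $\Omega$ with boundary values $\mathbf u\circ h$. It depends smoothly on $h$.

A root orthogonal to a point of $h\Omega$ is one of the finitely many roots orthogonal to $v_0$. That point is then the orthogonal complement in $hU$ of the projection of the root. For $h$ outside a proper analytic subset, non-proportional roots of this finite set have non-proportional projections. For such $h$, the ball $h\Omega$ leaves $\Sb^\circ$ only at finitely many nodes. So $\mathbf u\circ h=\mathbf u_h$ wherever the left side is defined. By continuity, the same holds for every $h$ near $1$. Hence $h\mapsto\mathbf u_h(v_0)$ gives a smooth extension of $\mathbf u$ near $(v_0,e_0)$.

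For each $v_0$, the vectors $e_0$ considered above are dense in the unit sphere of $v_0^\perp$. Since $\mathbf u$ is a polynomial of degree at most $4$ in $e$, interpolation at finitely many such vectors extends it to all of $\Sb$.
\end{proof}

\subsection{Compact quotients}
For a subspace $V\subset\LL_\R$ of signature $(3,4)$, set
$$
\Sb_V=\{(v,e)\in\Sb;\ v\subset V,\ e\in V\}.
$$
It is a union of leaves. We call $V$ {\it admissible} if the image in $O(V)$ of the stabilizer of $V$ in $\Gamma$ contains a cocompact lattice $\Gamma_V$ of $SO_0(V)$.

\begin{lem}\label{dense}
The union of the $\Sb_V$ with $V$ admissible is dense in $\Sb$.
\end{lem}

\begin{proof}
Consider the quadratic space $V_0=\la\sqrt2,\sqrt2,\sqrt2,-1,-1,-1,-1\ra$ over $\Q(\sqrt2)$. Its signatures at the two real places are $(3,4)$ and $(0,7)$. Its trace form over $\Q$ is the sum of three hyperbolic planes and $\la-2,-4\ra^4\cong\la-1\ra^8$. The space $\LL_\Q$ is the sum of three hyperbolic planes and $\la-1\ra^{16}$, so the trace form embeds in $\LL_\Q$.

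The group $\operatorname{Res}_{\Q(\sqrt2)/\Q}SO(V_0)$ is then an anisotropic $\Q$-subgroup of $SO(\LL_\Q)$, with real points $SO(3,4)\times SO(7)$. Its intersection with $\Gamma$ is a cocompact lattice by \cite{BH}. So the summand $V$ of $V_0\otimes_\Q\R$ of signature $(3,4)$ is admissible. So are its translates under $SO(\LL_\Q)$. This group is dense in $SO(\LL_\R)$, which acts transitively on $\Sb$.
\end{proof}

The next lemma is a Bochner argument in the manner of Matsushima \cite{Ma}.

\begin{lem}\label{bochner}
Let $V$ be admissible. Let $u$ be a smooth $\Gamma_V$-invariant function on $\Sb_V$ which is independent of $e$. If $(\square+1)u=0$, then $u=0$.
\end{lem}

\begin{proof}
Regard $u$ as a function on the compact manifold $\Gamma_V\backslash SO_0(3,4)$, invariant under $SO(3)\times SO(4)$. Let $X_{ia}$ $(1\le i\le3$, $1\le a\le4)$ be the left invariant vector fields given by the standard boosts. Set
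$$
u_{ab}=\sum_iX_{ia}X_{ib}u,\qquad u^{ij}=\sum_aX_{ia}X_{ja}u .
$$
The hypothesis holds for every unit vector $e$, so $u_{ab}=-\delta_{ab}u$ by polarization. For the $L^2$-norms this gives
$$
\sum\|u_{ab}\|^2=4\|u\|^2,\qquad\|\nabla u\|^2:=\sum\|X_{ia}u\|^2=4\|u\|^2 .
$$
The commutators $[X_{ia},X_{jb}]$ annihilate $u$. Hence $[X_{ia},X_{ja}]X_{jb}u=X_{ib}u$ for $i\ne j$, and $[X_{ia},X_{ib}]X_{jb}u=X_{ja}u$ for $a\ne b$, with no summation. Let $R=\sum(X_{ia}X_{jb}u,X_{ja}X_{ib}u)_{L^2}$. Two integrations by parts give
$$
\sum\|u_{ab}\|^2=R-8\|\nabla u\|^2,\qquad\sum\|u^{ij}\|^2=R-9\|\nabla u\|^2 .
$$
Subtracting, we get $\sum\|u^{ij}\|^2=0$. Since $\sum_iu^{ii}=-4u$, the lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Main Theorem \ref{main} and of Theorem \ref{second}]
By Proposition \ref{extend}, $\mathbf u$ solves \eqref{sys} on all of $\Sb$. Let $V$ be admissible. The function $C-C'$ attains its maximum and its minimum on $\Sb_V$, and it is annihilated by $\square-15$. By the maximum principle on the leaves, it vanishes on $\Sb_V$. Then $B-B'$ is annihilated by $\square-3$, so it vanishes for the same reason. Now Lemma \ref{bochner} applies to $Z-Z'$ and to $Q-Q'$. So $\mathbf u=0$ on $\Sb_V$, and by Lemma \ref{dense} on $\Sb$.

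The equality $Z=Z'$ is the Main Theorem. The equality $Q=Q'$ then reads $\Phi_0(E_4/\Delta)=960\pi Z+240\pi Q$. Since $\int|\nabla\Rm|^2=24\int\tr W^3$, this is Theorem \ref{second}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
By \cite{CY}, $k(s,x,x)\ge(4\pi s)^{-2}$. Integrate \eqref{regular} over the diagonal and split the integral at $s_0=1/4\pi$. This gives
$$
\zeta_g(1)\ge-s_0-\frac1{16\pi^2s_0}+\frac{e^{-s_0\lambda_1}}{\lambda_1}\ge\frac1{\lambda_1}-\frac3{4\pi}.
$$
The result now follows from the Main Theorem.
\end{proof}

\begin{thebibliography}{LSWY}

\bibitem[An]{An} M. T. Anderson, {\it Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. {\bf 2} (1989), 455--490.

\bibitem[BKN]{BKN} S. Bando, A. Kasue, H. Nakajima, {\it On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. {\bf 97} (1989), 313--349.

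\bibitem[BPV]{BPV} W. Barth, C. Peters, A. Van de Ven, {\it Compact Complex Surfaces}, Springer, 1984.

\bibitem[Be]{Be} A. L. Besse, {\it Einstein Manifolds}, Springer, 1987.

\bibitem[Bo]{Bo} R. E. Borcherds, {\it Automorphic forms with singularities on Grassmannians}, Invent. Math. {\bf 132} (1998), 491--562.

\bibitem[BH]{BH} A. Borel, Harish-Chandra, {\it Arithmetic subgroups of algebraic groups}, Ann. of Math. {\bf 75} (1962), 485--535.

\bibitem[BCP]{BCP} G. Bossard, C. Cosnier-Horeau, B. Pioline, {\it Four-derivative couplings and BPS dyons in heterotic CHL orbifolds}, SciPost Phys. {\bf 3} (2017), 008.

\bibitem[BCCL]{BCCL} L. S. Brown, R. D. Carlitz, D. B. Creamer, C. Lee, {\it Propagation functions in pseudoparticle fields}, Phys. Rev. D {\bf 17} (1978), 1583--1597.

\bibitem[CY]{CY} J. Cheeger, S.-T. Yau, {\it A lower bound for the heat kernel}, Comm. Pure Appl. Math. {\bf 34} (1981), 465--480.

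\bibitem[De]{De} A. Derdzi\'nski, {\it Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. {\bf 49} (1983), 405--433.

\bibitem[FXY]{FXY} J. Fu, Y. Xiao, S.-T. Yau, {\it Explicit Ricci-flat metrics on Kummer K3 surfaces}, arXiv:2610.11077.

\bibitem[Gi]{Gi} P. B. Gilkey, {\it Invariance Theory, the Heat Equation, and the Atiyah--Singer Index Theorem}, 2nd ed., CRC Press, 1995.

\bibitem[HP]{HP} S. W. Hawking, C. N. Pope, {\it Symmetry breaking by instantons in supergravity}, Nuclear Phys. B {\bf 146} (1978), 381--392.

\bibitem[H1]{H1} N. Hitchin, {\it Compact four-dimensional Einstein manifolds}, J. Differential Geom. {\bf 9} (1974), 435--441.

\bibitem[H2]{H2} N. Hitchin, {\it $L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. {\bf 211} (2000), 153--165.

\bibitem[KTZ]{KTZ} S. Kachru, A. Tripathy, M. Zimet, {\it K3 metrics}, arXiv:2006.02435.

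\bibitem[KOP]{KOP} E. Kiritsis, N. Obers, B. Pioline, {\it Heterotic/type II triality and instantons on $K_3$}, arXiv:hep-th/0001083.

\bibitem[Kr]{Kr} P. B. Kronheimer, {\it A Torelli-type theorem for gravitational instantons}, J. Differential Geom. {\bf 29} (1989), 685--697.

\bibitem[LY]{LY} P. Li, S.-T. Yau, {\it On the parabolic kernel of the Schr\"odinger operator}, Acta Math. {\bf 156} (1986), 153--201.

\bibitem[LSWY]{LSWY} Y.-H. Lin, S.-H. Shao, Y. Wang, X. Yin, {\it Supersymmetry constraints and string theory on K3}, arXiv:1508.07305.

\bibitem[Lu]{Lu} M. Ludewig, {\it The trace and the mass of subcritical GJMS operators}, arXiv:1704.07218.

\bibitem[Ma]{Ma} Y. Matsushima, {\it On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces}, Ann. of Math. {\bf 75} (1962), 312--330.

\bibitem[OP]{OP} N. Obers, B. Pioline, {\it Eisenstein series and string thresholds}, Comm. Math. Phys. {\bf 209} (2000), 275--324.

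\bibitem[Tod]{Tod} A. Todorov, {\it Determinants of the Calabi--Yau metrics on K3 surfaces, discriminants, theta lifts and counting problems in the A and B models}, arXiv:math/0612161.

\bibitem[Tos]{Tos} V. Tosatti, {\it Limits of Calabi--Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. {\bf 11} (2009), 755--776.

\bibitem[Ya]{Ya} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\bibitem[Yo1]{Yo1} K.-I. Yoshikawa, {\it $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space}, Invent. Math. {\bf 156} (2004), 53--117.

\bibitem[Yo2]{Yo2} K.-I. Yoshikawa, {\it Real $K3$ surfaces without real points, equivariant determinant of the Laplacian, and the Borcherds $\Phi$-function}, arXiv:math/0601428.

\end{thebibliography}
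\end{document}
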